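\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algpseudocode}
\usepackage{algorithm}
\usepackage{fullpage}
\usepackage{hyperref}

\title{Diagonalization with Entrywise Backward Error\\ in Logarithmic Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\meps}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\magn}[1]{\|#1\|}
\newcommand{\bmat}[1]{\begin{bmatrix}#1\end{bmatrix}}
\newcommand{\alg}[1]{\textnormal{\texttt{#1}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

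\begin{document}
\maketitle

\begin{abstract}
Rounding a matrix to floating point changes each entry by a small fraction of that entry. General-purpose eigenvalue algorithms change each entry by a small fraction of the norm, and so can lose eigenvalues that the input determines to full accuracy. Algorithms avoiding this loss in low precision have been known only for special classes of matrices.

This paper gives one for all Hermitian matrices. On input $A$, it diagonalizes a random Hermitian $H$ with $|H_{ij}-A_{ij}|\le\eps|A_{ij}|$ for all $i,j$, and finds every eigenvalue of $H$ to relative error $\eps$. It uses $O(\log(n/\eps))$ bits of precision, and polylogarithmically many matrix multiplications for each of the at most $n$ orders of magnitude occupied by the spectrum. Nothing is assumed about the condition number, the sparsity pattern or the sizes of the entries. The same holds for the singular values of any matrix. The method also solves any nonsingular linear system with entrywise backward error in $\wt O(n^{2.872})$ operations, and finds the eigenvalues of any complex matrix with entrywise backward error in $\wt O(n^{3.872})$ operations.
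\end{abstract}

\section{Introduction}

This paper asks whether a matrix can be diagonalized as accurately as its floating point entries allow. Write $|A|$ for the matrix of absolute values of $A$, and read inequalities between matrices entrywise. Given a Hermitian $A$ and an accuracy $\eps$, we want a matrix $U$ and a real diagonal $D$ such that, for some Hermitian $H$ and some $\wt U$,
\begin{equation}\label{eq:goal}
|H-A|\le\eps|A|,\qquad H=\wt UD\wt U^*,\qquad \magn{\wt U-U}\le\eps,\qquad\magn{U^*U-I}\le\eps .
\end{equation}
The first condition says that $H$ differs from $A$ by the kind of error already made in storing $A$. Zeros stay zero and tiny entries stay tiny. The other conditions are the multiplicative form of accuracy used in \cite{DM04}. They force each entry of $D$, however small, to be relatively close to an eigenvalue of $H$. Thus (\ref{eq:goal}) gives correct leading digits for every eigenvalue whose leading digits are determined by those of the entries.

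The usual guarantee $\magn{A-UDU^*}\le\eps\magn A$ says nothing about eigenvalues below $\eps\magn A$, and weighting the rows and columns does not repair this. For small $t>0$, consider
\[
A=\bmat{1&1&1\\1&t&0\\1&0&t}.
\]
One eigenvalue is $t$ and the others are near $2$ and $-1$. There is no cancellation in $\det A=t^2-t-t$, so a perturbation as in (\ref{eq:goal}) moves all three by a relative $O(\eps)$. On the other hand, any weights with $r_ic_j\ge|A_{ij}|$ have $r_1c_1\ge t^{-1/2}$ or $r_2c_2\ge t^{1/2}$. When $t\ll\eps^2$, errors of size $\eps r_ic_j$ can therefore destroy either the largest eigenvalue or the smallest.

Earlier work falls into three groups.

\emph{Normwise stable algorithms.} Building on stable fast multiplication and QR decomposition \cite{DDHK07,DDH07}, Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGKS23} diagonalize any matrix in near matrix multiplication time with polylogarithmic precision. Shah \cite{Sha25} reduces the precision to $\lg(1/\eps)+O(\log n+\log\log(1/\eps))$ bits in the Hermitian case. Colbrook \cite{Col26} computes a Schur form with $O(\log(n/\eps))$ bits in near cubic time. All of these measure the backward error in norm.

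\emph{High relative accuracy for special classes.} Demmel and Kahan \cite{DK90} compute all singular values of a bidiagonal matrix to high relative accuracy. Similar results followed for scaled diagonally dominant matrices \cite{BD90}, positive definite matrices \cite{DV92} and acyclic matrices \cite{DG93}. Demmel et al.\ \cite{DGESVD99} unify many such results by reducing the singular value problem to an accurate rank-revealing factorization, which must then be obtained separately for each class. Even for linear systems, the classical theorems on entrywise backward stability \cite{Ske79,Ske80} assume that the system is neither too ill-conditioned nor too badly scaled. Entrywise accurate solvers for diagonally dominant systems with nonpositive off-diagonal entries are given in \cite{GNY25}.

\emph{Extra precision.} A normwise algorithm resolves every eigenvalue if it is given about $\lg\kappa(A)$ extra bits. If the entries have exponents in $[-E,E]$, this can be of order $nE$, which is exponential in the length of an exponent. Demmel \cite{Dem02} formalizes this difficulty in his long exponent model. He conjectures that in this model even deciding singularity is NP-hard, which would rule out relative accuracy for the eigenvalues of $A$ itself. He also asks which properties of a nonsymmetric matrix allow all of its eigenvalues to be computed accurately.

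To our knowledge, no algorithm was known to achieve (\ref{eq:goal}) on every input, either with $O(\log(n/\eps))$ bits of precision and $\poly(n,\log(1/\eps))$ operations, or in polynomial time in the long exponent model.

\subsection{Contributions}

Let $T(n)$ be the cost of stable matrix multiplication and QR decomposition. In this summary the failure probability is inverse polynomial.

The main result is Theorem \ref{thm:main}. It achieves (\ref{eq:goal}) for every Hermitian matrix using
\[
O(\log(n/\eps))\text{ bits of precision}\qquad\text{and}\qquad O\big(s\cdot T(n)\log^3(n/\eps)\big)\text{ operations}.
\]
Here $s\le n$ is the number of intervals $[t,(n/\eps)t]$ needed to cover the absolute values of the nonzero eigenvalues of $H$. The distances between these intervals do not matter. For bounded $s$ the algorithm runs in near matrix multiplication time. Proposition \ref{prop:lower} shows that such a runtime on all inputs would give the same runtime for minimum weight triangle.

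Section \ref{sec:general} gives two consequences for arbitrary complex matrices. Theorem \ref{thm:solve} solves $Ax=b$ with entrywise backward error, for every nonsingular $A$, in $\wt O(n^{1/2}T(n))$ operations. Theorem \ref{thm:general} computes all eigenvalues of an entrywise perturbation of $A$ to high relative accuracy in $\wt O(n^{3/2}T(n))$ operations. Here $\wt O$ hides powers of $\log(nE/\eps)$. For randomized algorithms, the second theorem gives an answer to Demmel's question: it is enough that small relative changes of the entries cause small relative changes of the eigenvalues.

There are two main new ingredients. The first, in Section \ref{sec:scaling}, computes every entry of $|M^{-1}|b$ to within a factor of two, however widely those entries range. It alternates $O(\log n)$ low precision inversions with shortest path computations. It needs a diagonal scaling that makes $M$ well conditioned, and a property of $M$ that a random entrywise perturbation supplies.

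The second, in Sections \ref{sec:border} and \ref{sec:descent}, provides the scalings. We border $H$ with as many random rows and columns as there are eigenvalues left to find. Crossing a gap in the spectrum, of any width, is then an exact diagonal rescaling of the bordered matrix. Passing a group of eigenvalues shrinks the border, and we show that the current scaling survives this change. At each group, the normwise algorithm of \cite{Sha25} extracts the eigenpairs.

\subsection{Model of computation}

We use the standard model with unit roundoff $\meps$, that is, with $\lg(1/\meps)$ bits of precision. Arithmetic operations and square roots have relative error at most $\meps$, comparisons are exact, and there is no overflow or underflow. An operation lengthens an exponent by $O(1)$ bits, so our operation counts imply polynomial time in the long exponent model. A matrix is \emph{given} if we hold each entry to relative error $\sqrt{\meps}$. All statements refer to the exact matrix. We specify precision only up to a constant factor, so the square root is harmless.

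We write $\magn\cdot$ for the spectral norm, $\magn\cdot_\infty$ for the largest absolute row sum, and $\one$ for the all-ones vector. Products, quotients and powers of vectors are entrywise. The \emph{dilation} of $B$ is the Hermitian matrix $\left[\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\right]$, whose nonzero eigenvalues are plus and minus the nonzero singular values of $B$. The accuracy $\eps$ and the failure probability $\theta$ lie in $(0,1/2]$. Unspecified polynomial factors are dangerous inside loops, so every bound carried from one iteration to the next has an explicit exponent.

The next proposition limits how fast (\ref{eq:goal}) can be achieved. A related reduction for entrywise inversion appears in \cite{GNY25}. Minimum weight triangle was only recently shown to be truly subcubic \cite{AV26}, and we know of no algorithm for it that approaches matrix multiplication time.

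\begin{proposition}[Lower bound]\label{prop:lower}
Consider an $n$-vertex graph with integer weights in $[0,W]$. In $O(n^2)$ operations one can write down a symmetric $A$ of order $8n$, whose nonzero entries are powers of two with exponents of size $\poly(n,W)$, with the following property. Let $\eps=1/(800n)$, and let $H$ be Hermitian with $|H-A|\le\eps|A|$. From the eigenvalues of $H$, known to relative error $\eps$, one can read off the minimum weight of a triangle through each vertex.
\end{proposition}
\begin{proof}
Give loops and missing edges weight $3W+1$. Let $X_{ij}=2^{-\ell w_{ij}}$, where $\ell$ is the least integer with $2^\ell>4n^2$. Index a matrix $B$ of order $4n$ by two copies $J_1,J_2$ of the vertex set, followed by $1,1',2,2',\dots,n,n'$. Its nonzero parts are
\[
B_{J_1J_1}=B_{J_2J_2}=I,\qquad B_{[n]J_1}=B_{J_1J_2}=B_{J_2[n]}=X,\qquad B_{ii'}=B_{i'i}=1 .
\]
Consider the leading principal minor ending at index $i$, and let $k$ be its order. A nonzero term in its expansion must swap $l$ with $l'$ for every $l<i$, contain one cycle $i\to J_1\to J_2\to i$, and fix all other indices. These terms have the same sign. So the minor has absolute value $(X^3)_{ii}$, and an entrywise relative perturbation of size $\eps$ changes it by at most one percent.

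Let $A$ be the dilation of $\Delta B\Delta$, where $\Delta=\diag(2^{-h},2^{-2h},\dots,2^{-4nh})$. Then $H$ is the dilation of $\Delta\wt B\Delta$ with $|\wt B-B|\le\eps|B|$. The product of the $k$ largest singular values of $\Delta\wt B\Delta$ is the norm of its matrix of $k\times k$ minors. The factors $\Delta$ multiply the leading minor by $2^{-hk(k+1)}$, and every other minor by at most $2^{-h}$ times that. There are at most $2^{8n}$ minors of $\wt B$, each at most $(8n)^{4n}$. For $h=\ell(9W+3)+O(n\log(2n))$ we therefore obtain $(X^3)_{ii}$ to within a factor of two. If $w$ is the least weight of a closed walk of length three through $i$, then $2^{-\ell w}\le(X^3)_{ii}\le n^22^{-\ell w}$. This determines $w$.
\end{proof}

\subsection{Subroutines}

\begin{definition}[From \cite{DDHK07,DDH07}]
$\alg{MM}(A,B)$ returns $AB$ with error at most $\poly(n)\meps\magn A\magn B$. $\alg{QR}(A)$ returns a matrix within $\poly(n)\meps$ of the unitary factor in a QR decomposition of some $A'$ with $\magn{A'-A}\le\poly(n)\meps\magn A$. Both use at most $T(n)$ operations, where $T$ is increasing, $T(n)\ge n^2$ and $T(2n)=O(T(n))$. One may take $T(n)=O(n^{\omega_0})$ for any fixed $\omega_0$ above the matrix multiplication exponent, for instance $\omega_0=2.372$ \cite{ADVXXZ25}.
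\end{definition}

\begin{definition}[From \cite{Sha25}]
For Hermitian $R$, $\alg{EIGH}(R,\delta)$ uses $O(\log(n/\delta))$ bits and $O(T(n)\log^3(n/\delta))$ operations. With probability at least $1-\delta$ it returns a matrix $W$ and a real vector $\wh f$ with
\[
\magn{R-W\diag(\wh f)W^*}\le\delta\magn R,\qquad\magn{W^*W-I}\le\delta .
\]
\end{definition}
The main theorem of \cite{Sha25} gives these bounds with probability $1/2$ in $O(T(n)\log^2(n/\delta))$ operations. To get the stated form, run it $O(\log(1/\delta))$ times with accuracy $\delta/\poly(n)$ and test both residuals in the Frobenius norm.

\begin{definition}
Let $0<\sigma\le1/4$. A \emph{$\sigma$-perturbation} of $B$ has entries $B_{kl}(1+\sigma\xi_{kl})$, where the real and imaginary parts of the $\xi_{kl}$ are independent and uniform on $[-1,1]$. A \emph{Hermitian $\sigma$-perturbation} of a Hermitian $B$ is defined in the same way above the diagonal, with $\xi_{lk}=\overline{\xi_{kl}}$ and with $\xi_{kk}$ uniform on $[-1,1]$.
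\end{definition}
As in \cite{Sha25}, we assume constant time samplers that are coupled to a uniform variable with absolute error $O(\meps)$, and to a standard complex Gaussian with relative error $O(\meps)$. Perturbations and Gaussian matrices are then given, in the sense above.

\section{Diagonal scaling}\label{sec:scaling}

We will only invert matrices that have been made well conditioned. For these, the Newton--Schulz iteration suffices (see also \cite{PS91}).

\begin{lemma}[Inversion]\label{lem:inv}
Let $S$ have order $N$, and let $\magn S,\magn{S^{-1}}\le\kappa$ with $\kappa\ge2$. For $\delta\le1/2$, one can compute $S^{-1}$ to error $\delta$ in norm with $O(\log(\kappa/\delta))$ calls to \alg{MM} and $O(\log(\kappa N/\delta))$ bits. It is enough to know $S$ to error $(\delta/\kappa)^{C}$ in norm, for an absolute constant $C$.
\end{lemma}
\begin{proof}
Start from $Y=S^*/(2\kappa^2)$ and iterate $Y\gets Y(2I-SY)$. Let $\rho=\magn{I-SY}$. An exact step squares $I-SY$. While $\rho<1$ we have $\magn Y\le2\kappa$, so at the stated precision a computed step gives $\rho'\le\rho^2+\xi$, where $\xi=\delta\kappa^{-4}/16$. Initially $1-\rho\ge\kappa^{-4}/4$. While $\rho\ge1/2$, each step multiplies $1-\rho$ by at least $5/4$. Afterwards $\rho'\le\rho/2+\xi$. After $O(\log(\kappa/\delta))$ steps, $\rho\le3\xi$ and $\magn{Y-S^{-1}}\le\kappa\rho\le\delta$.
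\end{proof}

For the rest of this section, $M$ is a given invertible matrix of order $N$, and $X=M^{-1}$.

\begin{definition}
$M$ is \emph{$K$-tame} if $|X||M||X|\le K|X|$. A positive vector $d$ is a \emph{$\kappa$-scaling} of $M$ if $|X||M|d\le\kappa d$.
\end{definition}

Tameness says that the entrywise condition number of inversion is at most $K$. Scalings in this sense go back to Bauer \cite{Bau63} and Skeel \cite{Ske79}. If $d$ is a $\kappa$-scaling, put
\begin{equation}\label{eq:S}
e=|M|d,\qquad S=\diag(e)^{-1}M\diag(d).\qquad\text{Then}\quad\magn S_\infty=1,\quad\magn{S^{-1}}_\infty\le\kappa .
\end{equation}
We record some immediate facts.
\begin{itemize}
\item $|M||X|\ge I$ and $|X||M|\ge I$.
\item If $d$ is a $\kappa$-scaling and $d/\alpha\le d'\le\beta d$, then $d'$ is an $\alpha\beta\kappa$-scaling.
\item If $M$ is $K$-tame, then $|X|b$ is a $K$-scaling for every positive vector $b$.
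\item For positive diagonal $D_1,D_2$, the matrix $D_1MD_2$ is $K$-tame if $M$ is. It has the $\kappa$-scaling $D_2^{-1}d$ if $M$ has the $\kappa$-scaling $d$.
\end{itemize}

\begin{lemma}\label{lem:scaled}
Suppose we hold a $\kappa$-scaling $d$ of $M$, and let $e=|M|d$.
\begin{enumerate}
\item[(a)] With $O(\log(\kappa N/\delta))$ bits and as many calls to \alg{MM}, one can compute $\wh X$ such that $|\wh X_{ik}-X_{ik}|\le\delta d_i/e_k$ for all $i,k$.
\item[(b)] If $M$ is $K$-tame, then one use of (a) with $\delta=1/(10N)$ yields a $2K$-scaling $d'=\alg{REFRESH}(d)$ with $d\le d'\le2\kappa d$.
\end{enumerate}
\end{lemma}
\begin{proof}
The entries of $e$ are sums of nonnegative terms, so we can form the matrix $S$ of (\ref{eq:S}) with entrywise relative error $O(N\sqrt{\meps})$. Invert it by Lemma \ref{lem:inv} and undo the scaling. This proves (a). For (b), we have $d\le|X|e\le\kappa d$, and $|\wh X|e$ differs from $|X|e$ by at most $d/10$. So the computed value of $d'=\frac32|\wh X|e$ lies between $|X|e$ and $2|X|e$, and $|X|e$ is a $K$-scaling.
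\end{proof}

Our aim is to compute $y=|X|b$ entrywise, for $b\ge0$. Starting from a scaling $d\ge y$, Lemma \ref{lem:scaled} only reveals the entries for which $y_i/d_i$ is not too small. Lowering the other entries of $d$ by a polynomial factor at a time could take arbitrarily long. The next lemma shows that the large entries of $S^{-1}$ already predict a constant fraction of every $\log(d_i/y_i)$.

\begin{lemma}[Path estimate]\label{lem:path}
Let $M$ be $K$-tame with $K\ge1000N$. Let $d$ be a $2K$-scaling, and let $b\ge0$ satisfy $|X|b\le d$. With $e,S$ as in (\ref{eq:S}), put
\[
\beta=b/e,\qquad r=(|X|b)/d,\qquad\eta=K^{-11},\qquad h_{kj}=K^3\min(\eta,|S_{kj}|).
\]
Let $P$ be a set of pairs $(i,k)$ that contains all those with $|(S^{-1})_{ik}|\ge2\eta$ and none with $|(S^{-1})_{ik}|<\eta/2$. Let $w$ be the least nonnegative vector such that
\begin{equation}\label{eq:w}
w_i\ge\beta_k\quad\text{and}\quad w_i\ge h_{kj}w_j\qquad\text{for all }(i,k)\in P\text{ and all }j.
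\end{equation}
Then
\[
\max\big(K^{-12}w^3,\ K^{-16N}w\big)\le r\le4Kw\qquad\text{and}\qquad|S^{-1}||S|w\le K^{10}w .
\]
\end{lemma}
\begin{proof}
We have $r=|S^{-1}|\beta$. Also $\beta\le\one$, because $e\ge|M||X|b\ge b$. The entries of $|S|$ are at most $1$, and the row sums of $|S^{-1}|$ are at most $2K$.

Let $Y$ agree with $S^{-1}$ on $P$ and vanish elsewhere. Put $F=I-YS=(S^{-1}-Y)S$. The second expression gives $|F_{ij}|\le2N\eta$. For $i\ne j$, the first gives $|F_{ij}|\le2K\max_{k:(i,k)\in P}|S_{kj}|$. Taking the smaller bound, we get for $i\ne j$
\[
|F_{ij}|\,w_j\le2K^{-2}\max_{k:(i,k)\in P}h_{kj}w_j\le2K^{-2}w_i .
\]
Also $|F_{ii}|\le2K^{-2}$. Hence $|F|w\le w/2$. Since $\magn F_\infty\le2N^2\eta<1$, we have $S^{-1}=\sum_{t\ge0}F^tY$. It follows that for $v\ge0$,
\[
|Y|v\le\alpha w\quad\Longrightarrow\quad|S^{-1}|v\le2\alpha w .
\]
For $v=\beta$ we may take $\alpha=2K$, which gives $r\le4Kw$. For $v=|S|w$, use $|S_{kj}|\le K^8h_{kj}$ to get $v_k\le NK^8w_i$ whenever $(i,k)\in P$. So we may take $\alpha=2NK^9$, which gives $|S^{-1}||S|w\le K^{10}w$.

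It remains to bound $r$ from below. Every $h_{kj}$ is at most $K^{-8}$. So a nonzero $w_i$ equals the product along a best chain of constraints (\ref{eq:w}), which consists of one factor $\beta_k$ followed by $\ell\le N-1$ factors $h_{kj}$. At the start $i_0$ of the chain, $r_{i_0}\ge(\eta/2)\beta_k\ge K^{-12}\beta_k$. Tameness of $S$ gives $|S^{-1}||S|r\le Kr$. So at a step from $j$ to $i'$, with $(i',k)\in P$,
\[
r_{i'}\ge K^{-1}(\eta/2)|S_{kj}|\,r_j\ge K^{-16}h_{kj}r_j .
\]
Multiplying along the chain gives $r_i\ge K^{-12-16\ell}w_i\ge K^{-16N}w_i$. Finally $w_i\le K^{-8\ell}$, so $K^{-16\ell}\ge w_i^2$ and $r_i\ge K^{-12}w_i^3$.
\end{proof}

A valid set $P$ is found by computing $S^{-1}$ to error $\eta/4$ and keeping the entries of size at least $\eta$. Then $w_i$ is the largest product along a path to the column vertex $i$ in the following graph. A source is joined to each row vertex $k$ with weight $\beta_k$. Each column vertex $j$ is joined to each row vertex $k$ with weight $h_{kj}$. The row vertex $k$ is joined to the column vertex $i$ with weight $1$ if $(i,k)\in P$. Dijkstra's algorithm finds these products with $O(N^2)$ multiplications and comparisons. No subtraction occurs, so with $O(\log K)$ bits the computed vector is within a factor of two of $w$. We call it $\alg{PATHS}(d,b)$.

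\begin{algorithm}[H]
\caption{$(Z,d')=\alg{RESCALE}(M,d,b)$}\label{alg:rescale}
\begin{algorithmic}[1]
\Require $M$ is $K$-tame with $K\ge1000N$, $d$ is a $K^{40}$-scaling, and $b\ge0$ is nonzero.
\Ensure $Z$ is the support of $y=|M^{-1}|b$. The vector $d'$ is a $4K$-scaling with $d'\ge y/2$, and $d'_i\le2y_i$ for $i\in Z$.
\State $d\gets\alg{REFRESH}(d)$, multiplied by a scalar large enough that $|M|d\ge4Kb$\label{st:norm}
\State $w\gets\alg{PATHS}(d,b)$;\quad $Z\gets\{i:w_i>0\}$
\State $b\gets b+\gamma|M|d$, where $\gamma=K^{-16N-3}\min_{i\in Z}w_i$\label{st:floor}
\For{$\lceil2\lg N\rceil+10$ rounds}
\State $w\gets\alg{PATHS}(d,b)$;\quad $d\gets\alg{REFRESH}(8Kwd)$
\EndFor
\State\Return $Z$ and $|\wh X|b$, where $\wh X$ comes from Lemma \ref{lem:scaled}(a) with $\delta=K^{-51}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Guarantee for \alg{RESCALE}]\label{thm:rescale}
Algorithm \ref{alg:rescale} meets its specification with $O(\log K)$ bits of precision and $O(T(N)\log^2K)$ operations.
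\end{theorem}
\begin{proof}
After Step \ref{st:norm}, $d$ is a $2K$-scaling and $y\le d/2$. By Lemma \ref{lem:path}, $Z$ is the support of $y$, and $y_i\ge K^3\gamma d_i/2$ on $Z$. Step \ref{st:floor} makes $b$ positive. Apart from a negligible relative rounding error, it increases $|X|b$ by at most $2K\gamma d$. On $Z$ this is a relative change of at most $4K^{-2}$. From now on $y$ denotes $|X|b$ for the new $b$, so that $0<y\le d$.

We claim that $d$ remains a $2K$-scaling with $d\ge y$. Let $w$ be the exact vector of Lemma \ref{lem:path}. The vector passed to \alg{REFRESH} lies between $4Kwd$ and $16Kwd$. By that lemma it is at least $y$ and is a $4K^{10}$-scaling. So \alg{REFRESH} returns a $2K$-scaling between $y$ and $K^{12}wd$, which proves the claim.

Moreover, the ratio $r=y/d$ is replaced by
\[
r'\ge K^{-12}r/w\ge\max\big(K^{-16N-12}\one,\ K^{-16}r^{2/3}\big).
\]
So $L=\max_i\log_K(1/r_i)$ is replaced by at most $\min(16N+12,\ 16+2L/3)$. After the first round $L-48\le16N$, and each later round multiplies this bound by $2/3$. The loop therefore ends with $L\le49$.

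Since $b\le e$, the vector $|\wh X|b$ differs from $y$ by at most $N\delta d\le y/K$. As $y$ is a $K$-scaling, the output has the required properties. The cost is that of $O(\log(2N))$ inversions, each with $\kappa$ and $1/\delta$ at most $K^{O(1)}$.
\end{proof}

\begin{remark}
Reweighting by approximate distances until they become exact is a familiar device for shortest paths \cite{KS97}. The difficulty here is that an entry of an inverse is a signed sum over paths, which may cancel. Tameness limits the cancellation to a fixed power of $K$ per step, and the choice of $\eta$ makes each step long enough to pay for it.
\end{remark}

\section{Analysis of bordering}\label{sec:border}

Let $H$ be a Hermitian $\sigma$-perturbation of an $n\times n$ matrix. Order its eigenvalues $\lambda_1,\dots,\lambda_n$ so that their absolute values $\mu_1\le\dots\le\mu_n$ increase, and put $\mu_0=0$ and $\mu_{n+1}=\infty$. Let $v_1,\dots,v_n$ be corresponding orthonormal eigenvectors, let $V_m=[v_1\ \cdots\ v_m]$, and let $\nu$ be the nullity of $H$.

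Let $G,G'$ be independent $n\times n$ standard complex Gaussian matrices. Write $G_m$ for the first $m$ columns of $G$, and $G'_m$ for the first $m$ rows of $G'$. For $0\le m\le n$ and $\tau>0$, define
\[
M_m(\tau)=\bmat{H/\tau&G_m\\G_m'&0}.
\]
Random borders are a known way to remove small singular values \cite{PQ10}. We use them because changing $\tau$ is only a diagonal rescaling:
\begin{equation}\label{eq:cov}
M_m(\rho\tau)=\bmat{I/\rho\\&I}M_m(\tau)\bmat{I\\&\rho I}.
\end{equation}
So tameness has to be checked for only $n+1$ matrices, even though the algorithm chooses $\tau$ adaptively from an unbounded range.

The next lemma adapts an argument of Cheung and Cucker \cite{CC13}, who treat independent Gaussian noise of a common size on a fixed sparsity pattern. Entrywise relative noise was proposed as a model by Spielman and Teng \cite{ST04}.

\begin{lemma}\label{lem:tame}
Let $M$, of order $N$, be either $M_m(1)$ or a $\sigma$-perturbation of a fixed matrix. Fix $b\in\C^N$. With probability at least $1-\theta$, either $M$ is singular or $x=M^{-1}b$ satisfies
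\[
|M^{-1}||M||x|\le(N/\sigma\theta)^{O(1)}|x| .
\]
\end{lemma}
\begin{proof}
Let $f$ be $\det M$ or one of the $N$ numerators in Cramer's rule for $x$. The matrix $M$ is a function of at most $2N^2$ independent real random variables, each with density at most $1$, and $f$ has degree at most two in each of them. Fix all but one variable $t$. Unless $f$ then vanishes identically, $|\partial_tf|>L|f|$ forces $t$ to be within $2/L$ of a root. This has probability at most $8/L$. Take $L=33N^3/\theta$. With probability at least $1-\theta$, we have $|\partial_tf|\le L|f|$ for all $f$ and $t$, and every Gaussian entry of $M$ has absolute value at most $L$.

Let $f_{kl}$ be the derivative of $f$ in $M_{kl}$, when all $N^2$ entries are regarded as independent variables. Suppose $M_{kl}=a(1+\sigma(t+it'))$. Then
\[
(\partial_t-i\partial_{t'})f=2\sigma af_{kl},
\]
because this operator annihilates the conjugate entry if there is one. So $|M_{kl}f_{kl}|\le(2L/\sigma)|f|$. The same bound holds for a real diagonal entry. For a Gaussian entry, $|M_{kl}f_{kl}|\le L^2|f|$. The quotient rule now gives, in every case,
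\[
|(M^{-1})_{ik}M_{kl}x_l|=\Big|M_{kl}\frac{\partial x_i}{\partial M_{kl}}\Big|\le\frac{4L^2}{\sigma}|x_i| .
\]
Sum over $k$ and $l$.
\end{proof}

From now on $K=(n/\sigma\theta)^{C_0}$, where $C_0$ is a sufficiently large absolute constant. In particular $K\ge2000n$.

\begin{lemma}\label{lem:events}
With probability at least $1-\theta/2$, both of the following events occur.
\begin{enumerate}
\item[] Event I: every invertible $M_m(\tau)$ is $K$-tame.
\item[] Event II: $\magn G,\magn{G'}\le K$, and for each $m\ge\max(\nu,1)$,
\[
\magn{(V_m^*G_m)^{-1}}\le K\qquad\text{and}\qquad\magn z\le K\magn{G_m'z}\ \text{ whenever }Hz\in\range(G_m).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For Event I, apply Lemma \ref{lem:tame} to each $M_m(1)$ and each standard basis vector $b$, and use (\ref{eq:cov}).

For Event II, condition on $H$. Markov's inequality for the squared Frobenius norm gives $\Pr(\magn G>K)\le n^2/K^2$, and likewise for $G'$. An $m\times m$ standard complex Gaussian matrix has a singular value below $1/K$ with probability at most $m/K^2$ \cite{Ede88}. This applies to $V_m^*G_m$. If that matrix is invertible and $m\ge\nu$, then $[H\ \ G_m]$ has rank $n$. So $\{z:Hz\in\range(G_m)\}$ lies in a subspace of dimension $m$ that is independent of $G'$. The restriction of $G_m'$ to this subspace is again an $m\times m$ Gaussian matrix. Hence Event II fails with probability at most $4n^2/K^2$.
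\end{proof}

The bordered matrix is well conditioned when $\tau$ lies between $\mu_m$ and $\mu_{m+1}$, and a corner of its inverse reveals $\mu_m$.

\begin{lemma}\label{lem:border}
Assume Event II, and let $\nu\le m\le n$. Then $M_m(\tau)$ is invertible for every $\tau>0$.
\begin{enumerate}
\item[(a)] If $\tau$ is within a factor $\alpha\ge1$ of a positive number in $[\mu_m,\mu_{m+1}]$, then $\magn{M_m(\tau)^{-1}}\le\alpha K^6$.
\item[(b)] For $m\ge1$ and any $\tau>0$, the lower right $m\times m$ block $\Gamma$ of $M_m(\tau)^{-1}$ satisfies $K^{-2}\mu_m\le\tau\magn\Gamma\le K^6\mu_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $\tau\in[\mu_m,\mu_{m+1}]$ be positive, and put $B=H/\tau$. The case $m=0$ is clear. Otherwise, suppose that
\[
Bz+G_ma=p,\qquad G'_mz=q,\qquad\magn p,\magn q\le1 .
\]
Let $a_0=(V_m^*G_m)^{-1}V_m^*p$, so $\magn{a_0}\le K$. The vector $p-G_ma_0$ is orthogonal to the columns of $V_m$. Since $\mu_{m+1}\ge\tau$, it equals $Bz_0$ for some $z_0$ with $\magn{z_0}\le2K^2$. The differences $z_1=z-z_0$ and $a_1=a-a_0$ satisfy $Bz_1+G_ma_1=0$. By Event II and $\mu_m\le\tau$,
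\[
\magn{z_1}\le K\magn{q-G'_mz_0}\le3K^4,\qquad\magn{a_1}\le K\magn{V_m^*Bz_1}\le3K^5 .
\]
Thus every solution $(z,a)$ has norm at most $K^6$. This proves invertibility, and (a) for $\alpha=1$. The other values of $\tau$ follow from (\ref{eq:cov}).

By (\ref{eq:cov}), $\tau\Gamma$ does not depend on $\tau$. Letting $\tau$ tend to $\mu_m$ within $[\mu_m,\mu_{m+1}]$ gives the upper bound in (b). For the lower bound take $\tau=1$, and let $Y$ be the upper right block of the inverse. Then $HY=-G_m\Gamma$ and $G'_mY=I$. So $Y$ has rank $m$, and for all $u$,
\[
\magn{HYu}\le K\magn\Gamma\magn u\le K^2\magn\Gamma\magn{Yu}.
\]
The min-max principle gives $\mu_m\le K^2\magn\Gamma$.
\end{proof}

\begin{lemma}[Shrinking the border]\label{lem:shrink}
Assume Events I and II. Let $m'<m$, and suppose that $M_m(\tau)$ and $M_{m'}(\tau)$ have inverses of norm at most $K^{15}$. If $d$ is within a factor of two of $|M_m(\tau)^{-1}|\one$, then its first $n+m'$ entries form a $K^{36}$-scaling of $M_{m'}(\tau)$.
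\end{lemma}
\begin{proof}
Let $M=M_m(\tau)$ and $M'=\diag(M_{m'}(\tau),I)$, so that $\magn{M-M'}\le2K$. We have
\[
M^{-1}=M'^{-1}\big(I+(M'-M)M^{-1}\big),
\]
and the same with $M$ and $M'$ exchanged. So corresponding rows of the two inverses have Euclidean norms within a factor $3K^{16}$, and absolute sums within a factor $K^{17}$. The truncated $d$ is therefore within a factor $2K^{17}$ of the $K$-scaling $|M_{m'}(\tau)^{-1}|\one$.
\end{proof}

\section{Spectral descent}\label{sec:descent}

Algorithm \ref{alg:main} works down the spectrum. The integer $m$ is the number of eigenvalues still to be found, and the cutoff $c$ separates them from those already found. Each pass locates the next occupied scale $\tau$, computes a resolvent at that scale, and diagonalizes the resolvent. We take $\sigma=\eps/2$ and $\delta=K^{-C_1}$, where $C_1$ is a sufficiently large absolute constant.

\begin{algorithm}[H]
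\caption{$[U,D]=\alg{DESCEND}(A,\eps,\theta)$}\label{alg:main}
\begin{algorithmic}[1]
\Require A nonzero Hermitian matrix $A$.
\Ensure Condition (\ref{eq:goal}) holds with probability at least $1-\theta$.
\State Sample a Hermitian $\sigma$-perturbation $H$ of $A$, and Gaussian matrices $G,G'$
\State $m\gets n$;\quad $\tau\gets2\magn A_F$;\quad $d\gets\one$;\quad $c\gets\infty$
\While{$m>0$, for at most $n$ passes,}
\State $(Z,y)\gets\alg{RESCALE}(M_m(\tau),d,b)$, where $b$ is $n$ zeros followed by $m$ ones\label{st:first}
\State If $Z$ contains no index $i>n$, leave the loop\label{st:exit}
\State $\rho\gets\max\{y_i:i\in Z,\ i>n\}$;\quad $\tau\gets\rho\tau$;\quad divide the last $m$ entries of $d$ by $\rho$\label{st:jump}
\State $(Z,d)\gets\alg{RESCALE}(M_m(\tau),d,\one)$\label{st:second}
\State Sample $x$ uniformly from $[1,2]$
\State Compute a Hermitian $\wh R$ within $\delta$ of $R=(H/\tau-xI)^{-1}$, using (\ref{eq:res}) below\label{st:res}
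\State $(W,\wh f)\gets\alg{EIGH}(\wh R,\delta)$;\quad $\wh\lambda_j\gets\tau(x+1/\wh f_j)$, or $\infty$ if $\wh f_j=0$
\State Choose $c'\in[K^{-8}\tau/2,\ K^{-8}\tau]$ at distance at least $K^{-8}\tau/(10n)$ from every $|\wh\lambda_j|$\label{st:cut}
\State For each $j$ with $c'<|\wh\lambda_j|<\min(c,K^4\tau)$, append $\wh\lambda_j$ to $D$ and column $j$ of $W$ to $U$\label{st:append}
\State $m\gets\#\{j:|\wh\lambda_j|<c'\}$;\quad $c\gets c'$;\quad keep only the first $n+m$ entries of $d$
\EndWhile
\State Append $m$ zeros to $D$, and the last $m$ columns of $\alg{QR}([U\ \ 0])$ to $U$\label{st:null}
\end{algorithmic}
\end{algorithm}

For Step \ref{st:cut}, split the interval into $n+1$ equal parts and take the midpoint of a part with no $|\wh\lambda_j|$ in its interior. We analyze one pass first, and then the whole loop. The invariant at the start of a pass is
\begin{equation}\label{eq:inv}
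m\ge\nu,\qquad d\text{ is a }K^{36}\text{-scaling of }M_m(\tau),\qquad\mu_m\le(1-1/K)c,\qquad\mu_{m+1}\ge(1+1/K)c .
\end{equation}

\begin{lemma}[Guarantee for one pass]\label{lem:local}
Suppose that a pass starts with (\ref{eq:inv}) and that Events I and II occur. The pass leaves the loop at Step \ref{st:exit} exactly when $m=\nu$. If $m>\nu$, assume also
\begin{enumerate}
\item[] Event III: $x$ has distance at least $1/K$ from the spectrum of $H/\tau$, and \alg{EIGH} succeeds.
\end{enumerate}
Then the pass restores (\ref{eq:inv}), with a new value $m'$ such that $\mu_{m'}<\mu_m/K$. The appended eigenvalues approximate $\lambda_{m'+1},\dots,\lambda_m$ to relative error $K^{-2}$. The appended blocks $U_0,D_0$ satisfy
\begin{equation}\label{eq:local}
\wt U_0D_0\wt U_0^*=\sum_{m'<k\le m}\lambda_kv_kv_k^*,\qquad\magn{\wt U_0-U_0}\le K^{-2},\qquad\magn{U_0^*U_0-I}\le K^{-2}
\end{equation}
for some $\wt U_0$ whose columns lie in the span of $v_{m'+1},\dots,v_m$. The pass uses $O(\log K)$ bits and $O(T(n)\log^3K)$ operations.
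\end{lemma}
\begin{proof}
\emph{The next scale.} By Lemma \ref{lem:border} and Event I, $M_m(\tau)$ is $K$-tame, so Theorem \ref{thm:rescale} applies in Step \ref{st:first}. The last $m$ entries of $|M_m(\tau)^{-1}|b$ are the row sums of $|\Gamma|$. By Lemma \ref{lem:border}(b), they all vanish exactly when $\mu_m=0$, that is, when $m=\nu$. Otherwise $\rho$ is within a factor $2\sqrt m$ of $\magn\Gamma$, and after Step \ref{st:jump},
\begin{equation}\label{eq:tau}
K^{-3}\mu_m\le\tau\le K^7\mu_m .
\end{equation}
By (\ref{eq:cov}), $d$ is a $2K^{36}$-scaling of the new matrix $M=M_m(\tau)$, where the factor two covers rounding. After Step \ref{st:second}, $d$ is within a factor of two of $|M^{-1}|\one$.

\emph{The resolvent.} By (\ref{eq:tau}) and Lemma \ref{lem:border}(a), $\magn{M^{-1}}\le K^{13}$. Hence $d\le K^{14}\one$. Also $|M|d\ge\frac12|M||M^{-1}|\one\ge\frac12\one$. Lemma \ref{lem:scaled}(a) therefore computes $M^{-1}$ \emph{in norm}, to any error $K^{-O(1)}$ we choose. Put
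\[
J=\bmat{-xI&-G_m\\-G'_m&I},\qquad\text{so that}\qquad M+J=\diag(H/\tau-xI,\ I),\qquad\magn J\le2K .
\]
Then
\begin{equation}\label{eq:res}
\diag(R,I)=M^{-1}(I+JM^{-1})^{-1}.
\end{equation}
By Event III, $\magn R\le K$. So $(I+JM^{-1})^{-1}=I-J\diag(R,I)$ has norm at most $3K^2$. Every matrix in (\ref{eq:res}) thus has norm $K^{O(1)}$. Step \ref{st:res} is carried out by Lemma \ref{lem:inv}, two multiplications and a symmetrization.

\emph{The eigenvalues.} For the rest of the proof, choose units so that $\tau=1$. Write $\lesssim\delta$ for a bound $K^{O(1)}\delta$ whose exponent does not depend on $C_1$. The eigenvalues of $R$ are $f_k=1/(\lambda_k-x)$. The matrix $W$ is within $\delta$ of a unitary matrix. By Weyl's inequality we can number its columns $w_j$ so that
\begin{equation}\label{eq:resid}
|f_j-\wh f_j|\lesssim\delta,\qquad|f_k-\wh f_j|\,|v_k^*w_j|\le\magn{Rw_j-\wh f_jw_j}\lesssim\delta .
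\end{equation}
If either $|\lambda_j|$ or $|\wh\lambda_j|$ is at most $2K^4$, then $|f_j|,|\wh f_j|\ge K^{-5}$, and so $|\lambda_j-\wh\lambda_j|\lesssim\delta$.

It follows that $c'$ has distance at least $K^{-9}\ge c'/K$ from every $\mu_j$, and that $|\wh\lambda_j|<c'$ exactly when $\mu_j<c'$. Next let $c^+=\min(c,K^4)$. By (\ref{eq:inv}) and (\ref{eq:tau}),
\[
K^{-7}\le\mu_m\le(1-1/K)c^+,\qquad\mu_{m+1}\ge(1+1/K)c^+ .
\]
So $|\wh\lambda_j|<c^+$ exactly when $j\le m$. Step \ref{st:append} therefore selects exactly the set $\mathcal I=\{m'+1,\dots,m\}$. For $j\in\mathcal I$ we have $K^{-9}\le\mu_j\le K^3$, so the relative error of $\wh\lambda_j$ is $\lesssim\delta$. Also $\mu_{m'}<c'\le K^{-8}\le\mu_m/K$.

We have $m'\ge\nu$, because $c'>0$. The number $\tau$ is within a factor $K^9$ of $c'\in[\mu_{m'},\mu_{m'+1}]$, so $\magn{M_{m'}(\tau)^{-1}}\le K^{15}$. Lemma \ref{lem:shrink} now completes the proof that (\ref{eq:inv}) is restored.

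\emph{The eigenvectors.} For $j\in\mathcal I$ and $k\notin\mathcal I$, we have $|\lambda_k-\lambda_j|\ge K^{-9}$ and $|\lambda_j-x|\le K^4$. Therefore
\[
|f_k-f_j|\ge\frac{|\lambda_k-\lambda_j|}{K^4\,(|\lambda_k-\lambda_j|+K^4)}\ge K^{-18},
\]
and (\ref{eq:resid}) gives $|v_k^*w_j|\lesssim\delta$. Let $V$ and $\Lambda$ hold the exact eigenvectors and eigenvalues indexed by $\mathcal I$, and put $Q=V^*U_0$. Then $\magn{U_0-VQ}\lesssim\delta$, so the square matrix $Q$ has $\magn{QQ^*-I}\lesssim\delta$. For $j,k\in\mathcal I$, dividing the second bound in (\ref{eq:resid}) by $|f_k\wh f_j|$ gives $|\lambda_k-\wh\lambda_j|\,|Q_{kj}|\lesssim\delta$. Hence $\magn{\Lambda Q-QD_0}\lesssim\delta$, and $\Lambda'=QD_0Q^*$ satisfies $\magn{\Lambda'-\Lambda}\lesssim\delta$.

Since $\magn{\Lambda^{-1}}\le K^9$, the binomial series defines $Y=(\Lambda\Lambda'^{-1})^{1/2}$, and $\magn{Y-I}\lesssim\delta$. The series has real coefficients, so $\Lambda'Y^*=Y\Lambda'$ and $Y\Lambda'Y^*=Y^2\Lambda'=\Lambda$. Thus $\wt U_0=VYQ$ satisfies (\ref{eq:local}) once $C_1$ is large enough.

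The pass makes two calls to \alg{RESCALE}, two further inversions and one call to \alg{EIGH}. This gives the stated cost.
\end{proof}

\begin{theorem}[Main guarantee]\label{thm:main}
Let $A$ be any nonzero $n\times n$ Hermitian matrix, and let $\eps,\theta\in(0,1/2]$. Run $\alg{DESCEND}(A,\eps,\theta)$ with $O(\log(n/\eps\theta))$ bits of precision. With probability at least $1-\theta$, its output satisfies (\ref{eq:goal}), and the eigenvalues of $H$ can be numbered so that
\[
|D_{jj}-\lambda_j|\le\eps|\lambda_j|\qquad\text{for all }j .
\]
On this event the number of operations is
\[
O\big(s\cdot T(n)\log^3(n/\eps\theta)\big),
\]
where $s\le n$ is the least number of intervals $[t,(n/\eps)t]$ that cover the absolute values of the nonzero eigenvalues of $H$.
\end{theorem}
\begin{proof}
The bound $|H-A|\le\eps|A|$ holds by construction. Event III depends on fresh randomness, and fails in any one pass with conditional probability at most $4n/K+\delta$. By Lemma \ref{lem:events}, with probability at least $1-\theta$ Events I and II occur and Event III occurs in every pass.

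Initially $\tau\ge\mu_n$, so $\magn{M_n(\tau)}\le2K$ and $\magn{M_n(\tau)^{-1}}\le K^6$. Thus $\one$ is a $K^8$-scaling, and (\ref{eq:inv}) holds. By Lemma \ref{lem:local}, it continues to hold and the loop ends with $m=\nu$. Each full pass divides $\mu_m$ by more than $K\ge n/\eps$, so there are at most $s$ full passes.

The blocks $\wt U_0$ from different passes have orthogonal ranges, and their terms in (\ref{eq:local}) sum to $H$. So before Step \ref{st:null}, $\magn{U^*U-I}=O(n/K^2)$. That step adds $\nu$ columns which, up to error $\poly(n)\meps$, are orthonormal and orthogonal to the earlier ones. Let $\wt U$ consist of the blocks $\wt U_0$ followed by these same $\nu$ columns. The corresponding entries of $D$ are zero, so $\wt UD\wt U^*=H$. Both $\magn{\wt U-U}$ and $\magn{U^*U-I}$ are $O(n/K^2)$, which is less than $\eps$.
\end{proof}

\begin{remark}[Singular values]
Apply the theorem to the dilation of any rectangular matrix $B$. Zeros are preserved, so $H$ is the dilation of some $\wt B$ with $|\wt B-B|\le\eps|B|$. We obtain every singular value of $\wt B$ to relative error $\eps$.
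\end{remark}

\section{Non-Hermitian problems}\label{sec:general}

If $H$ is nonsingular, the descent ends with $m=0$, and (\ref{eq:inv}) leaves us with a scaling of $H$ itself. If that is all we want, we are free to rescale the input first, and this reduces the number of passes to $O(\sqrt n)$. In this section the nonzero entries of the input matrix have absolute values in $[2^{-E},2^E]$, where $E\ge2$. Operation counts include integer operations on exponents.

\subsection{Linear systems}

\begin{lemma}\label{lem:anti}
Let $f$ be a polynomial in the variables $\xi_{kl}$ of a $\sigma$-perturbation, of total degree $N$ and of degree at most one in each variable. If a monomial of degree $N$ has coefficient $a$, then $|f|\ge|a|(\theta/N)^N$ with probability at least $1-\theta$.
\end{lemma}
\begin{proof}
Condition on the variables outside the monomial. This does not change its coefficient. Write $f=\alpha\xi+\beta$ in terms of one remaining variable $\xi$. Then $|f|\ge|\alpha|\theta/N$ except with probability $\theta/N$. Apply the same step to $\alpha$, and continue for $N$ steps in all.
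\end{proof}

\begin{lemma}[Finding a scaling]\label{lem:find}
Let $B$ have order $N$ and at least one nonzero term in the expansion of its determinant. Let $M$ be a $\sigma$-perturbation of $B$. With probability at least $1-\theta$, $M$ is invertible and we can compute an $(N/\sigma\theta)^{O(1)}$-scaling of it. This takes $O(\log(N/\sigma\theta))$ bits of precision and
\[
O\big(\sqrt N\,T(N)\log^3(N/\sigma\theta)+N^{5/2}\log(NE)\big)
\]
operations.
\end{lemma}
\begin{proof}
We begin with the assignment scaling of \cite{ON96}. Give each nonzero entry an integer weight within one of $\lg|B_{kl}|$. The algorithm of Gabow and Tarjan \cite{GT89} finds a maximum weight assignment in $O(N^{5/2}\log(NE))$ operations. It also finds dual variables that are feasible, and tight on the assignment, up to an additive constant. Rounding them gives row and column scalings by powers of two. After these are applied, all entries of $|B|$ are at most $1$, and those on the assignment are at least a positive absolute constant. It suffices to treat the rescaled matrix.

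Now $\magn M\le2N$. Run \alg{DESCEND} with failure parameter $\theta/2$, taking for $H$ the dilation of $M$, which is a Hermitian $\sigma$-perturbation of the dilation of $B$. By Lemma \ref{lem:anti}, applied to the monomial of the assignment, $|\det M|\ge K^{-O(N)}$ except with probability $\theta/2$. Suppose there are $p$ passes. In the $t$-th pass, $\mu_m\le2NK^{1-t}$. Therefore
\[
K^{-O(N)}\le|\det M|^2=\mu_1\cdots\mu_{2N}\le(2N)^{2N}K^{-p(p-1)/2},
\]
and $p=O(\sqrt N)$. The descent ends with a $K^{36}$-scaling of $H$. The matrix $|H^{-1}||H|$ is block diagonal, with second block $|M^{-1}||M|$. So the last $N$ entries form a $K^{36}$-scaling of $M$.
\end{proof}

\begin{theorem}[Linear systems]\label{thm:solve}
For any nonsingular $A\in\C^{n\times n}$ and any $b\in\C^n$, one can compute $\wh x$ such that, with probability at least $1-\theta$,
\[
\wt A\wh x=b\qquad\text{for some }\wt A\text{ with }|\wt A-A|\le\eps|A| .
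\]
This takes $O(\log(n/\eps\theta))$ bits of precision and $O(\sqrt n\,T(n)\log^3(n/\eps\theta)+n^{5/2}\log(nE))$ operations.
\end{theorem}
\begin{proof}
Assume $b\ne0$. Let $M$ be an $(\eps/4)$-perturbation of $A$. Lemmas \ref{lem:tame} and \ref{lem:find} give $K=(n/\eps\theta)^{O(1)}$ such that, with probability at least $1-\theta$, the following hold: $M$ is $K$-tame, we have a $K$-scaling of it, and $x=M^{-1}b$ satisfies $|M^{-1}||M||x|\le K|x|$. The last bound shows that $y=|M^{-1}||b|$ satisfies $|x|\le y\le K|x|$.

Call \alg{RESCALE} with right side $|b|$. It returns the support $Z$ of $x$, and a scaling $d$ with $|M|d\ge|b|/2$ and $d_i\le2K|x_i|$ on $Z$. Compute $\wh X$ from this $d$ by Lemma \ref{lem:scaled}(a). Let $\wh x$ equal $\wh Xb$ on $Z$ and zero elsewhere. For $i\in Z$, the error in $\wh x_i$ is at most $2n\delta d_i$, plus a rounding error $O(n\sqrt{\meps})d_i$. With $\delta=K^{-3}$ this gives $|\wh x-x|\le(\eps/4)|x|$. So $x=(I+\Delta)\wh x$ for a diagonal $\Delta$ with $\magn\Delta\le\eps/3$. Take $\wt A=M(I+\Delta)$.
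\end{proof}

\subsection{Eigenvalues of arbitrary matrices}

Lemma \ref{lem:find} will let us evaluate the logarithmic derivative of a characteristic polynomial. We then find the roots by subdivision, discarding empty regions by means of Cauchy sums. This approach to root-finding, including randomized exclusion tests, has been developed by Pan and coauthors \cite{IP22,PGLZ23}. We prove the version we need, which covers annuli as well as discs.

\begin{lemma}[Exclusion test]\label{lem:test}
Let $p$ have degree $n$, let $c\in\C$, and let $-\infty\le a\le b<\infty$. Let $N(t)$ be the number of roots $\lambda$ with $a-t\le\ln|\lambda-c|\le b+t$. There is a test that always rejects if $N(1)=0$, and accepts with probability at least $1-\theta$ if $N(0)\ge1$. It uses $O(\log^3(2n)\log(1/\theta))$ values of $(z-c)p'(z)/p(z)$, each to absolute error $1/100$. The points $z$ are chosen independently of $p$ and satisfy $a-1\le\ln|z-c|\le b+1$.
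\end{lemma}
\begin{proof}
For a positive integer $q$, define
\[
\Sigma(w)=\frac1q\sum_{\zeta^q=1}w\zeta\,\frac{p'(c+w\zeta)}{p(c+w\zeta)}=\sum_{\lambda}\frac1{1-((\lambda-c)/w)^q},
\]
where the last sum runs over the roots with multiplicity. Let $v$ be uniform on the rectangle $[-1,1]+i[0,2\pi]$. The function $1/|1-e^u|$ is locally integrable, has period $2\pi i$, and is bounded for $|\mathrm{Re}\,u|\ge1$. So $C=\sup_{\alpha\in\C}\mathbb E\,|1-\alpha e^{-v}|^{-1}$ is finite. Choose a positive integer $J=O(\log(2n))$ with $(1+1/(16C))^J\ge n$, and put $q=2J\lceil1+\ln(200n)\rceil$. For $0\le j<J$ and $t=(j+\frac12)/J$, let
\[
\Delta_j=\Sigma(e^{b+t+v/q})-\Sigma(e^{a-t+v/q}),
\]
omitting the second term if $a=-\infty$.

A root counted by $N(j/J)$ contributes to $\Delta_j$ a number within $1/(50n)$ of $1$. A root not counted by $N((j+1)/J)$ contributes at most $1/(50n)$ in absolute value. The contribution of any other root has expected absolute value at most $2C$.

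If $N(1)=0$, then $|\Delta_j|\le1/50$ for every $j$. If $N(0)\ge1$, then since $N(1)\le n$, some $j$ has $N((j+1)/J)\le(1+1/(16C))N(j/J)$. For this $j$, Markov's inequality shows that with probability at least $1/2$ the other roots contribute at most $N(j/J)/4$ in total. In that case $|\Delta_j|\ge3/4-1/50$. The test samples each $\Delta_j$ independently $\lceil\lg(1/\theta)\rceil$ times, and accepts if some computed value has absolute value at least $1/2$.
\end{proof}

\begin{theorem}[Arbitrary matrices]\label{thm:general}
Let $A\in\C^{n\times n}$, and put $L=\log(nE/\eps\theta)$. With $O(L)$ bits of precision and $n^{3/2}T(n)L^{O(1)}$ operations, one can compute numbers $\wh\lambda_1,\dots,\wh\lambda_n$ with the following property. With probability at least $1-\theta$, there is a matrix $\wt A$ with $|\wt A-A|\le\eps|A|$ whose eigenvalues, listed with multiplicity, satisfy $|\wh\lambda_j-\lambda_j|\le\eps|\lambda_j|$ for all $j$.
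\end{theorem}
\begin{proof}
\emph{The polynomial.} Put $\sigma=\eps/20$. Using the same variables $\xi_{kl}$ for every $z$, let
\[
M(z)=\bmat{zD_1&A'\\D_2&D_3}\qquad\text{be a $\sigma$-perturbation of}\qquad\bmat{zI&A\\I&I}.
\]
The roots of $p(z)=\det M(z)$ are the eigenvalues of $\wt A=D_1^{-1}A'D_3^{-1}D_2$, and $|\wt A-A|\le\eps|A|$.

All roots are at most $2n2^E$ in absolute value, and the leading coefficient is at most $4^n$. Consider the lowest coefficient of $p$ that is not identically zero in the $\xi_{kl}$. Each permutation contributing to it supplies its own monomial of degree $2n$, with coefficient at least $(\sigma2^{-E})^{2n}$ in absolute value. Lemma \ref{lem:anti} therefore bounds the product of the nonzero roots from below. Except with probability $\theta/3$, every nonzero root has $|\ln|\lambda||<R$, for a known power of two $R=O(n(E+L))$.

\emph{Evaluation.} For a fixed $z\ne0$,
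\[
\varphi(z):=\frac{zp'(z)}{p(z)}=\sum_{j=1}^n\frac z{z-\lambda_j}=\sum_{i=1}^nM(z)_{ii}\,(M(z)^{-1})_{ii}.
\]
Find a $\kappa$-scaling of $M(z)$ by Lemma \ref{lem:find}, and apply Lemma \ref{lem:scaled}(a). Since $|M_{ii}|d_i\le e_i$, each term of the last sum is at most $\kappa$ in absolute value and is computed with error $O(\delta)$. So for $|\ln|z||=O(R)$, we can evaluate $\varphi(z)$ with any absolute error and failure probability $e^{-O(L)}$ we choose. This takes $O(L)$ bits and $\sqrt n\,T(n)L^{O(1)}$ operations.

\emph{Subdivision.} Work on the cylinder with coordinate $u=\ln z$. First bisect the range $-R\le\mathrm{Re}\,u\le R$ repeatedly, down to intervals of length $1$. At each level, keep the intervals accepted by Lemma \ref{lem:test} with $c=0$. A kept interval is within distance $1$ of some $\ln|\lambda_j|$, so $O(n)$ are kept per level.

Next cut each remaining strip into cells of size $h\times2\pi h$, with $h=2^{-10}$, and quarter the cells repeatedly. The cell with center $\ln c$ lies in the disc $|z-c|\le4h|c|$, and we keep it if Lemma \ref{lem:test} accepts this disc. The values needed by the test are $\varphi(z)(z-c)/z$, where $|z-c|\le|z|$. A kept cell is within $O(h)$ of a root, so again $O(n)$ are kept per level. Stop when $h$ is a sufficiently small constant times $\eps/n$. There are $O(L)$ levels. Give each test failure probability $e^{-O(L)}$. Then, except with probability $\theta/3$, the final cells cover all nonzero roots.

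\emph{Multiplicities.} Add to the final cells all cells that touch them, and let $\Omega$ be a connected component of the union. It has $O(n)$ cells, so its diameter is at most $\eps/2$. Its boundary has distance at least $h$ from every root. By the argument principle, the number of roots in $\Omega$ is
\[
\frac1{2\pi i}\oint_{\partial\Omega}\varphi(e^u)\,du .
\]
Within distance $h/2$ of the boundary, the integrand is analytic and of size $O(n/h)$. Each edge has length at most $2\pi h$, so Gauss quadrature with $k$ nodes has error $O(n)2^{-\Theta(k)}$ on it. Thus $k=O(\log(2n))$ nodes per edge determine the integer. Output $e^u$ for a point $u\in\Omega$, with this multiplicity. After all components are treated, fill the remaining places with zeros.

\emph{Adaptivity.} We made $nL^{O(1)}$ evaluations, at points that depend on the $\xi_{kl}$. However, there are only $e^{O(L)}$ possible intervals and cells over all levels. Imagine that their test points are all drawn in advance. Together with the quadrature nodes of all possible edges, they form a set of $e^{O(L)}$ points that is independent of the $\xi_{kl}$. By a union bound, the evaluation succeeds at all of them except with probability $\theta/3$. Each point that is actually used can be computed to relative error $\sqrt{\meps}$ in $L^{O(1)}$ operations.
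\end{proof}

\begin{remark}[Limitations]
The algorithms are randomized, and the perturbation is complex even when $A$ is real. The constant multiplying $\lg(1/\eps)$ in the precision is large, whereas it is $1$ in the normwise result of \cite{Sha25}. Theorem \ref{thm:general} returns no eigenvectors. Finally, the worst case of Theorem \ref{thm:main} costs about $n$ matrix multiplications, and Proposition \ref{prop:lower} leaves open whether cubic time is possible.
\end{remark}

\end{document}
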